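# The Kodaira Dimension of the Moduli of (1,t)-Polarised Abelian Surfaces

Claude

*Autonomous unpublished manuscript*

The moduli space $\mathcal A_t$ of $(1,t)$-polarised abelian surfaces is the quotient of the Siegel upper half-plane $\mathbb H_2$ by the paramodular group $\Gamma_t$. It is unirational for $t\le 12$ and $t=14,16,18,20$ (see [GP]), and Gritsenko [Gr1] showed that it has positive geometric genus for all but twenty values of $t$. We write $\kappa(\mathcal A_t)$ for the Kodaira dimension of a smooth projective model.

For a prime $p$, the space $\mathcal A_{p^2}$ is of general type if $p\ge 11$, by O'Grady [OG] and Gritsenko–Sankaran [GS]. So is $\mathcal A_p$ if $p>71$ or $p=37,43,53,61,67$, by Sankaran [Sa1] and Erdenberger [Er]. These results leave open the other primes from $13$ to $71$ (see [Sa2]) and, for instance, all composite squarefree $t$ that are not small. We settle every case.

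**Theorem A.** *The Kodaira dimension of $\mathcal A_t$ is*

- *$-\infty$ for $t\le 12$ and $t=14,15,16,18,20,24,30,36$;*
- *$0$ for $t=13,17,19,21,22,23,25,26,27,28,32,35,40,42,48,60$;*
- *$1$ for $t=29,31,33,34,38,39,44,45,50,54,56$;*
- *$2$ for $t=41,47,49,52,55,63,66,72,84,90$;*
- *$3$ for all other $t$, in particular for all $t>90$.*

The lower bounds come from Gritsenko's lifts of Jacobi forms, mostly of the weight 3 theta blocks of [GSZ] and [GPY]. For the upper bounds we restrict pluricanonical forms to curves in the boundary. The use of leading Fourier–Jacobi coefficients and Newton polygons for such estimates is in the spirit of [Ao] and [PY].

## 1. Compactification

Let $L=2U\oplus\langle-2t\rangle$. By [GH], $\Gamma_t/\pm1$ is the kernel of the action of $\mathrm{SO}^+(L)$ on $L^\vee/L=\mathbb Z/2t$. Hence the group $W=\{w\bmod 2t: w^2\equiv1\bmod 4t\}$ acts on $\mathcal A_t$. Its element $-1$ is the involution $\iota:(\tau,z,\omega)\mapsto(t\omega,z,\tau/t)$.

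Put $q=e^{2\pi i\tau}$, $\zeta=e^{2\pi iz}$, $\xi=e^{2\pi it\omega}$ and $dZ=d\tau\wedge dz\wedge d\omega$. A modular form $G$ is a series in monomials $q^n\zeta^r\xi^m$. We call $\ell=(n,r,m)$ an *exponent* and $r^2-4tnm$ its *discriminant*. For $x=(b,j,a)\in\mathbb Z^3$ put
$$x(\ell)=bn-jr+am,\qquad \nu(x)=ab-tj^2 .$$
Every primitive $x$ with $a,b,\nu(x)\ge0$ defines a toroidal boundary divisor $D_x$ (see [AMRT]). Let $v_x(G)$ be the minimum of $x(\ell)$ over the exponents occurring in $G$. If $G$ has weight $3k$ then $G\,(dZ)^k$ has order $v_x(G)-k$ along $D_x$. We call $G$ *$k$-canonical* if $G\,(dZ)^k$ is regular on a smooth projective model. In that case
$$v_x(G)\ge k\quad\text{for all }x. \tag{1}$$
Cusp forms of weight 3 are $1$-canonical [Fr].

Put $e=(0,0,1)$ and $S=D_e$. This is the universal elliptic curve modulo $\pm1$. We write $\mu=v_e(G)$, so that $G=g(\tau,z)\xi^\mu+\cdots$ with $g$ a Jacobi form of index $\mu t$. If $\nu(x)=0$ and $\gcd(a,b)=1$ then $D_x=wS$, where $w\in W$ is $-1$ exactly at the primes dividing $\gcd(a,t)$. In particular $D_{(1,0,0)}=\iota S$.

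We use the fan dual to the convex hull of all exponents with $n>0$ and negative discriminant. We resolve it equivariantly, taking the minimal resolution of the two-dimensional cones. Then $X$ denotes a resolution of this compactification, and of any rational map under discussion, which changes nothing where both are already regular.

## 2. Modular forms and canonical forms

A Jacobi cusp form $\phi=\sum c(n,r)q^n\zeta^r$ of weight $w$ and index $t$ lifts [Gr1] to a cusp form for $\Gamma_t$,
$$\mathrm{Lift}(\phi)=\sum_{n,m\ge1}\sum_r\sum_{d\mid(n,r,m)}d^{w-1}c(nm/d^2,r/d)\,q^n\zeta^r\xi^m .$$
The space of lifts is stable under $W$ by [GH]. In weight 3, $\iota$ multiplies $\mathrm{Lift}(\phi)\,dZ$ by $-1$.

Let $\vartheta_a=\vartheta(\tau,az)$, where $\vartheta$ is the odd theta function. The *theta quark* $\vartheta_a\vartheta_b\vartheta_{a+b}/\eta$ is a holomorphic Jacobi form of weight 1 and index $Q=a^2+ab+b^2$, with a cubic character. It is cuspidal if $3\nmid Q$ (see [GSZ]), and hence also for $(a,b)=(3,6)$. Each $Q$ that we use determines the positive integers $a,b$.

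We write $[Q_1,Q_2,Q_3]$ for a product of three quarks and call it a *block*. Its *entries* are the nine numbers $a_i,b_i,a_i+b_i$. All blocks below are cusp forms of weight 3 and index $Q_1+Q_2+Q_3$.

The product formula for $\vartheta$ gives the Newton polygon of a block. There is an edge of slope $dn/dr=0$ from $(1,-s)$ to $(1,s)$, where $s$ is half the sum of the entries. Along the edge of slope $j/b$ (in lowest terms) the coefficients are those of $\pm\prod(1-Y^{a/b})$, the product being over the entries $a$ divisible by $b$. Also $c(n,r)$ depends only on $r^2-4tn$ and $r\bmod 2t$, and is odd in $r$. Every assertion below that a coefficient of a block is zero or nonzero is read off from these rules.

**Lemma 2.1.** *Suppose some canonical forms define a map from $X$ with image of dimension $d$, and let $T$ be a component of a general fibre. Then $\kappa(X)=\kappa(T)+d$. In particular, suppose a net of canonical forms maps $X$ onto $\mathbb P^2$. Then $\kappa(X)=3$ if a fixed component of the net dominates $\mathbb P^2$, and $\kappa(X)=2$ otherwise.*

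*Proof:* The first statement is [Mo], Proposition 1.14, since $K_X$ minus the pull-back of an ample divisor is effective. For a net with fixed part $R$ we have $\deg K_T=R\cdot T$. ∎

We also need a configuration that occurs for five values of $t$.

| $t$ | $x=(b,1,a)$ | $\nu(x)$ | $\ell_1,\ \ell_2,\ \ell_3$ | blocks |
|---|---|---|---|---|
| 49 | (6,1,9) | 5 | (1,13,1), (2,19,1), (3,34,2) | [21,21,7], [27,19,3] |
| 55 | (6,1,10) | 5 | (1,14,1), (2,20,1), (3,36,2) | [21,21,13], [27,21,7] |
| 64 | (7,1,10) | 6 | (1,15,1), (2,22,1), (3,39,2) | [48,13,3], [49,12,3], [31,21,12] |
| 72 | (7,1,11) | 5 | (1,16,1), (2,23,1), (3,41,2) | [31,28,13], [37,28,7] |
| 90 | (8,1,12) | 6 | (1,18,1), (2,26,1), (3,46,2) | [31,31,28], [49,28,13] |

**Lemma 2.2.** *In these cases every cusp form has $v_x\ge2$, and its terms with $x(\ell)=2$ are those at $\ell_1,\ell_2,\ell_3$. These terms define a linear form on $D_x$, viewed as a toric plane. The lifts of the listed blocks give independent linear forms.*

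*Proof:* We have $2x=e+(b+1,1,a-2)+(b-1,1,a+1)$, and each summand is at least $1$ on the exponents of a cusp form. So $x(\ell)\ge2$, with equality exactly when the three values are $1,1,2$ in some order.

For $t\ne64$, the first block has a nonzero coefficient at $\ell_1$ but not at $\ell_2$, while the second has one at $\ell_2$. For $t=64$ the nonzero coefficients are at $\{\ell_2\}$, $\{\ell_2,\ell_3\}$ and $\{\ell_1,\ell_3\}$ respectively. ∎

## 3. General type

We begin with the low weight cusp form trick used in [GS], [Sa1] and [Er]. The new point is that the singularities impose no conditions, whatever $t$ is.

**Proposition 3.1.** *If $\Gamma_t$ has a nonzero cusp form $f$ of weight 2, then $\mathcal A_t$ is of general type.*

*Proof:* First, $f$ vanishes on any divisor of $\mathbb H_2$ fixed pointwise by an element $\ne\pm1$. Such an element is an involution of the symplectic lattice $\Lambda$, with rank two eigenlattices satisfying $2\Lambda\subset\Lambda_+\oplus\Lambda_-\subset\Lambda$. Therefore $\Gamma(2)\times\Gamma(2)\subset\mathrm{SL}(\Lambda_+)\times\mathrm{SL}(\Lambda_-)$ lies in $\Gamma_t$. But $\Gamma(2)$ has no cusp forms of weight 2.

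It suffices to show that $f^kG$ is $k$-canonical for every modular form $G$ of weight $k$. Take a neat normal subgroup and a smooth equivariant toroidal compactification $X'$, with boundary $\Delta$, such that an element preserving a cone fixes its rays. Then $\Omega^1_{X'}(\log\Delta)=\mathrm{Sym}^2\mathbb E$, where $\mathbb E$ is the Hodge bundle. Put $\lambda=\det\mathbb E$.

Let $E$ be a prime divisor on $X$, and extend $\mathrm{ord}_E$ to a $\mathbb Q$-valued valuation $v$ of $X'$. Let $A$ be its log discrepancy for $(X',\Delta)$. The order of $f^kG\,(dZ)^k$ along $E$ is $k(A+v(f)-1)+v(G)$, so we must show that $A+v(f)\ge1$. Certainly $A+v(f)>0$, because $f$ vanishes on $\Delta$.

Choose a generator $\gamma$ of the inertia group so that an eigenfunction $u$ has eigenvalue $e^{2\pi iv(u)}$. At a general point of the centre of $v$, let $\gamma$ act on $\lambda$ by $e^{2\pi i\theta}$, with $0\le\theta<1$. Then $A\equiv3\theta$ and $v(f)\equiv-2\theta$, so
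$$A+v(f)\equiv\theta \pmod 1 .$$
We may therefore assume $\theta>0$.

Choose eigencoordinates $u_i$ that include equations for the components of $\Delta$. Then $A\ge\sum v(u_i)$, the sum being over the other coordinates. The determinant of $\gamma$ on $\mathbb E$ is an eigenvalue on $\mathrm{Sym}^2\mathbb E$, so one of those other coordinates, say $u_1$, has eigenvalue $e^{2\pi i\theta}$. Hence $A\ge v(u_1)\ge\theta$.

If $A+v(f)<1$, it follows that $v(f)=0$ and $A=v(u_1)$. The first equation shows that the centre is not in $\Delta$. The second then shows that it is the divisor $u_1=0$, which $\gamma$ fixes. But $f$ vanishes there, a contradiction. ∎

By the dimension formula of [SZ], Jacobi cusp forms of weight 2 and index $t$ exist for all $t>180$ (see [HS]). Evaluating it for $t\le180$ leaves ninety exceptions, which form the set $S_0$ of [DE], Theorem 3.1. They are the 57 values listed in Theorem A together with the 33 values treated in the rest of this section.

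Given blocks $\phi_1,\dots,\phi_4$ of index $t$, let $s_i$ be half the sum of the entries of $\phi_i$. Let $\alpha$ be the largest entry in any of them, and $u_i$ its multiplicity in $\phi_i$. Let $v_i(N)$ be the number of triples of entries of $\phi_i$ with sum $N$, and let $\beta$ be the largest $N$ for which some $v_i(N)\neq0$.

**Lemma 3.2.** *The four lifts are algebraically independent in either of the following cases.*

*(a) We have $\beta>s_i$ for all $i$, and $\det\big(1,s_i,u_i,v_i(\beta)\big)\ne0$.*

*(b) We have $\phi_1\phi_2=\phi_3\phi_4$, the matrix $(1,s_i,u_i)$ has rank 3, and $v_1(N)+v_2(N)\ne v_3(N)+v_4(N)$ for some $N$ exceeding every $s_i$ and every sum of two entries of a block.*

*Proof:* For a block put $h=\prod(\zeta^{a/2}-\zeta^{-a/2})$ and $P=6+\sum(\zeta^a+\zeta^{-a})$, both taken over the entries. Let $e_3$ be the third elementary symmetric function of the 24 monomials in $P$. The lift is a power series in $p_1=q+\xi$ and $p_2=q\xi$. Expanding the theta product to order $q^4$ gives
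$$\mathrm{Lift}(\phi)=h\,p_2\,(1-Pp_1-P'p_2+\cdots),\qquad P'=e_3-P(\zeta)-P(\zeta^2)-4h(\zeta^2)/h(\zeta).$$
So at $p_1=p_2=0$ the logarithmic Jacobian of the ratios of the lifts is $\pm\det(1,\ \zeta h_i^{-1}dh_i/d\zeta,\ P_i,\ P'_i)$.

As $\zeta\to\infty$, the second column tends to $s_i$ and the third is $u_i\zeta^\alpha+\cdots$. We have $2\alpha\le\beta$, so in case (a) the fourth column is $v_i(\beta)\zeta^\beta+\cdots$, up to a multiple of $u_i\zeta^\beta$. Hence the determinant is nonzero. In case (b), the combination of rows with coefficients $1,1,-1,-1$ kills the first three columns but not the fourth. ∎

**Proposition 3.3.** *$\mathcal A_t$ is of general type for $t=62$, $t=71$ and every $t$ in the following table.*

| $t$ | blocks |
|---|---|
| 59 | [49,7,3], [43,13,3], [31,21,7], [21,19,19] |
| 68 | [52,13,3], [48,13,7], [43,13,12], [28,21,19] |
| 69 | [63,3,3], [43,19,7], [31,31,7], [31,19,19] |
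| 75 | [61,7,7], [43,19,13], [31,31,13], [28,28,19] |
| 76 | [61,12,3], [52,21,3], [43,21,12], [28,27,21] |
| 78 | [63,12,3], [43,28,7], [52,13,13], [31,28,19] |
| 81 | [67,7,7], [61,13,7], [43,31,7], [31,31,19] |
| 87 | [61,13,13], [52,28,7], [43,31,13], [31,28,28] |
| 94 | [75,12,7], [52,39,3], [52,21,21], [39,28,27] |
| 95 | [75,13,7], [49,43,3], [43,31,21], [37,31,27] |
| 96 | [76,13,7], [52,37,7], [52,31,13], [49,28,19] |
| 98 | [76,19,3], [52,43,3], [43,43,12], [49,28,21] |
| 100 | [84,13,3], [76,21,3], [76,12,12], [52,27,21] |
| 104 | [76,21,7], [73,28,3], [52,31,21], [49,28,27] |
| 105 | [79,13,13], [67,31,7], [43,31,31], [37,37,31] |
| 108 | [76,19,13], [73,28,7], [52,43,13], [52,28,28] |
| 110 | [79,28,3], [76,31,3], [76,21,13], [52,37,21] |
| 119 | [109,7,3], [73,43,3], [76,31,12], [49,49,21] |
| 120 | [79,28,13], [76,31,13], [73,28,19], [61,31,28] |
| 126 | [112,7,7], [67,52,7], [52,43,31], [52,37,37] |
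| 132 | [112,13,7], [73,52,7], [73,31,28], [52,52,28] |
| 140 | [109,28,3], [76,61,3], [57,52,31], [52,49,39] |
| 144 | [112,19,13], [79,52,13], [73,43,28], [52,49,43] |
| 150 | [124,19,7], [112,19,19], [79,52,19], [52,49,49] |
| 168 | [148,13,7], [124,37,7], [112,28,28], [76,49,43] |
| 180 | [148,19,13], [124,49,7], [124,28,28], [76,52,52] |

*Proof:* Each row satisfies Lemma 3.2(a). For instance, for $t=59$ we have $s=(13,13,14,15)$, $u=(1,0,0,0)$ and $v(17)=(0,1,0,0)$. For $t=62$ and $71$ apply (b), with $N=16$ and $17$ respectively, to
$$[28,21,13]\,[52,7,3]=[48,7,7]\,[31,28,3],\qquad [57,7,7]\,[31,21,19]=[49,19,3]\,[37,31,3].\quad∎$$

**Proposition 3.4.** *$\mathcal A_t$ is of general type for $t=46,51,64,70,80$.*

*Proof:* For $t=64$, Lemma 2.2 shows that $D_x$ is a fixed component of a net and dominates $\mathbb P^2$, so Lemma 2.1 applies. In the other cases we find an isolated base point.

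By [Gr2], Theorem 4.2 (see also [GPY], Theorem 8.3), the lift of a block is the restriction of a form for $2U\oplus3A_2(-1)$. That form vanishes exactly on the hyperplanes orthogonal to dual vectors of norm $-2/3$, and does so simply. Here $\langle2t\rangle\subset3A_2$ is spanned by the vector $\rho$ with components $(a_i,b_i,-a_i-b_i)\in A_2\subset\mathbb Z^3$.

Thus the lift vanishes only on Humbert surfaces. Take a primitive vector of $L^\vee$ of class $r$ and norm $-D/2t$, where $D=r^2-4tn$. The multiplicity along its hyperplane is $\sum_{d\ge1}f(d^2n,dr)$, where
$$f(n,r)=\#\{y\in3A_2^\vee:\ y^2=2n+\tfrac23,\ (y,\rho)=r\}.$$
Note that $f(n,r)=0$ if $D>4t/3$.

Let $H$ be the lattice of Hermitian $2\times2$ matrices over $\mathbb Z[i]$, with norm $2\det$. It is the orthogonal complement of $\langle2\rangle\oplus\langle2\rangle$ in $3U$. If $h=\left(\begin{smallmatrix}a&b\\ \bar b&c\end{smallmatrix}\right)$ is primitive of determinant $t$, then $h^\perp\subset3U$ is isomorphic to $L$, and $\langle2\rangle\oplus\langle2\rangle$ defines a point $p\in\mathbb H_2$. The Humbert surfaces through $p$ come from the elements $y\in H/\mathbb Zh$, with $n=\det y$ and $r=(h,y)$.

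For the matrices $h$ below, $H/\mathbb Zh$ has basis $u=\left(\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\right)$, $v=\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$, $w=\left(\begin{smallmatrix}0&0\\0&1\end{smallmatrix}\right)$, and $D$ is a positive definite form on it. Up to sign, its nonzero vectors with $D\le4t/3$ are among
$$w,\quad u-w,\quad u,\quad v,\quad v+w,\quad u+v,\quad u+v+w,\quad 2u+v,$$
which have $n=0,0,1,3,5,8,11,15$. For each block in the table, $f(n,r)$ is $1$ at the vector shown and $0$ at the other seven.

| $t$ | $a,b,c$ | values of $r$ | blocks |
|---|---|---|---|
| 46 | $7,3+i,8$ | 7,8,15,24,31,39,46,54 | [31,12,3]: $u$; [21,13,12]: $v$; [27,12,7]: $v+w$ |
| 51 | $7,2+i,8$ | 7,8,15,26,33,41,48,56 | [31,13,7]: $u$; [19,19,13]: $u+v$; [37,7,7]: $w$ |
| 70 | $8,3+i,10$ | 8,10,18,30,38,48,56,66 | [39,28,3]: $u$; [28,21,21]: $v$; [48,19,3]: $w$ |
| 80 | $9,3+i,10$ | 9,10,19,32,41,51,60,70 | [49,28,3]: $u$; [31,28,21]: $v$; [61,12,7]: $w$ |

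So the three lifts $F_i$ are local coordinates at $p$, and the exceptional divisor of the blow-up of $p$ dominates $\mathbb P^2$.

The stabiliser of $p$ acts on these coordinates by scalars. They are fourth roots of unity, since $F_i\,dZ$ is invariant. They are not $\pm i$, since the characteristic polynomial of the element would then be $(Y^2\pm\sqrt2\,Y+1)^2$. Hence the forms $F_i\,dZ$ vanish to order at least $4/2-1=1$ along the image of the exceptional divisor. Now apply Lemma 2.1. ∎

## 4. Curves in the boundary

Let $f$ be a weak Jacobi form of weight 0 and any index, with $f(\tau,0)$ a nonzero constant. Let $C\subset S$ be its zero curve. We call the branches of $C$ over $\tau=i\infty$ its *ends*.

An edge of the Newton polygon of $f$, of slope $j/b\in[0,\frac12]$ and lattice length $l$, gives $l$ ends. If the slope is $0$ or $\frac12$ it gives $l/2$ ends. In our examples the edge polynomials have simple roots, and each end has local parameter $q^{1/b}$. To an end we attach $x=(b,j,\lceil tj^2/b\rceil)$. With $B_2(s)=s^2-s+\frac16$, put
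$$\Lambda=\frac1{12}\sum_{\rm ends}b,\qquad \delta=\sum_{\rm ends}\Big(tbB_2(j/b)+\frac{\nu(x)}b\Big).$$

**Lemma 4.1.** *Let $G=g\xi^\mu+\cdots$ have weight $w$, and suppose $g$ vanishes on no component of $C$. Then*
$$w\Lambda+\mu\delta=z+\sum_{\rm ends}o_x .$$
*Here $z\ge0$ is the orbifold number of zeros of $g$ on $C$ away from the ends. The number $o_x\ge v_x(G)$ is the order of $g\xi^\mu$ at the end, a monomial with exponent $\ell$ being given order $x(\ell)$.*

*Proof:* The form $g\,(\vartheta/\eta)^{-2\mu t}$ has weight $w$ and index 0. It has no poles on $C$, because $C$ misses the zero section. Its order at an end is $o_x-\mu\nu(x)/b-\mu tbB_2(j/b)$. Apply the valence formula on $C$, which has degree $12\Lambda$ over the $j$-line. ∎

There is a similar estimate on torsion sections. Put $\mathrm{ord}_g(s)=\min(n-rs)+\mu ts^2$, the minimum being over the terms of $g$. This is even and has period 1, and $b\,\mathrm{ord}_g(j/b)\ge v_x(G)-\mu\nu(x)/b$. Let $n_b$ be the multiplicity of $g$ along the points $z=s\tau+s'$ of exact order $b$. The leading Taylor coefficient there is a modular form of weight $w+n_b$, so
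$$(w+n_b)/12\ \ge\ \text{the mean of }\mathrm{ord}_g(s)\text{ over those points}. \tag{2}$$

We use three pencils of curves. In each, $f$ is a general combination of two blocks divided by their common factor.

| | blocks | common factor | slopes of the ends |
|---|---|---|---|
| I | [19,7,3], [13,13,3] | [7,7,3] | $0,0,\frac15,\frac13,\frac12$ |
| II | [21,7,3], [12,12,7] | [13,3,3] | $0,0,0,\frac14,\frac25$ |
| III | [28,21,7], [37,12,7] | [13,12,7] | $0,0,0,\frac17,\frac14,\frac13,\frac25,\frac12$ |

Each pencil has a moving end whose slope occurs only once, so its general member is irreducible. The pencils are distinct, and we may use them for every $t$. Writing $\{\ \}$ for the fractional part,
$$\begin{aligned}
\delta_{\rm I}&=t/30+\{-t/2\}+\{-t/3\}+\{-t/5\},\\
\delta_{\rm II}&=t/20+\{-t/4\}+\{t/5\},\\
\delta_{\rm III}&=11t/420+\{-t/2\}+\{-t/3\}+\{-t/4\}+\{t/5\}+\{-t/7\}.
\end{aligned}$$
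In each case there are $3\Lambda+2$ ends. So for $k$-canonical $G$, Lemma 4.1 reads
$$z+\sum_{\rm ends}(o_x-k)=\mu\delta-2k, \tag{3}$$
and all terms on the left are nonnegative by (1).

**Proposition 4.2.** *Theorem A holds for the values of $t\neq44$ in its first three lists.*

*Proof:* The canonical ring is integral over its $W$-invariants, so we may assume that $G\,(dZ)^k$ is $W$-invariant. Call an end *standard* if $v_x(G)\ge\mu$ for all such $G$. Ends of slope $0$ are standard. An end of slope $\frac12$ is standard if $4\nmid t$, since then $x=(2,1,t/2)$ or $2x=e+(4,2,t)$.

We have $\delta_{\rm I}=1$ for $t=2,3,4,5,6,8,9,10,12,14,15,18,20,24,30$, and $\delta_{\rm II}=1$ for $t=1,7,11,16$. Then (3) gives $2(\mu-k)\le\mu-2k$, which is impossible. So $\kappa=-\infty$.

If $\delta=2$ and there are three standard ends, then $3(\mu-k)\le2(\mu-k)$, so $\mu=k$. Ratios of invariant $k$-canonical forms are then determined by their restrictions to $S$. Moreover, for any of the pencils with $\delta=2$, all terms of (3) vanish. So these ratios have no zeros or poles on a general member, and are constant on it.

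For $t=36$ we have $\delta_{\rm II}=2$, so $\mu=k$. Also $\mathrm{ord}_g(j/b)\ge k/b$ for $b\mid36$. By (2), $n_1,n_2,n_3,n_4,n_6$ are at least $9k,5k,3k,2k,k$. This gives $96k$ zeros in a period parallelogram, whereas $g$ has only $72k$. So $\kappa=-\infty$.

For the second list we have $\delta_{\rm I}=2$. Also $\delta_{\rm II}=2$ if $t\le40$, and $\delta_{\rm III}=2$ if $t=42,48,60$. The ratios are constant along two different pencils, hence constant. Since $p_g>0$ by [Gr1], we get $\kappa=0$.

For the third list we have $\delta_{\rm II}(31)=2$ and $\delta_{\rm III}(56)=2$, and $\delta_{\rm I}=2$ for the rest. As $t\neq44$ there are three standard ends, so $\kappa\le1$. Equality holds because there are two non-proportional blocks. For $t=29,31,56$ they appear in the table. For $t=33,34,38,39,45,50,54$ take, respectively,

- [19,7,7] and [13,13,7];
- [19,12,3] and [28,3,3];
- [19,12,7] and [28,7,3];
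- [19,13,7] and [13,13,13];
- [19,19,7] and [31,7,7];
- [19,19,12] and [31,12,7];
- [28,19,7] and [28,13,13]. ∎

**Proposition 4.3.** *$\kappa(\mathcal A_{44})=1$.*

*Proof:* We first show that $h^0(2K_X)\le3$. Let $G$ be $2$-canonical. Since $\delta_{\rm I}=2$, equation (3) gives $v_{(1,0,0)}(G)\le\mu$. Applying $\iota$ shows that equality holds. So $o_x=2$ at the ends of slopes $\frac15,\frac13,\frac12$.

If $\mu=2$, then $g$ therefore has a term on which $(5,1,9)$ takes the value 2. By (1) for $(1,0,0)$ and $(4,1,11)$, this term has $n=2,3$ or $4$. So it is enough to exclude $\mu\ge3$.

Suppose $\mu\ge3$, and consider the terms of $g$ on which $x=(3,1,15)$ takes the value 2. They form the edge of slope $\frac13$. Since $3x-e=(9,3,44)$ defines $\iota S$, we have $6-\mu\ge\mu$, so $\mu=3$. By (1) for $(4,1,11)$ and $(11,4,64)$, these terms have $12\le n\le18$. So the edge has length at most 6.

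On the other hand, $\mathrm{ord}_g$ is at least $3,1,\frac13$ at $0,\frac12,\frac13$, and is positive at $\frac16$. So (2) gives $n_3\ge6$ and $n_6\ge1$. The edge polynomial is then divisible by $(1-Y)^6(1+Y)$, a contradiction.

Next, $h^{2,0}(X)=0$ (compare [Ib]). Indeed, the Fourier–Jacobi coefficients of the $dz\wedge d\omega$ component of an invariant 2-form are Jacobi forms of weight 1, and these vanish by [Sk]. So the 2-form has zero wedge product with $d\tau$ and with all its translates, and is zero.

Now let $T$ be a general member of the moving part of the pencil given by [19,13,12] and [28,13,3]. By Lemma 2.1 it suffices to exclude $\kappa(T)\ge1$. The curve $C=T\cap S$ is a general member of pencil I, and by (3) it misses the divisor of any other form in the pencil. So $K_T\cdot C=0$. Also $C$ meets $\iota C$ at the two ends of slope 0. Thus $F=C+\iota C$ is nef and $K_T\cdot F=0$.

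If $\kappa(T)\ge1$, it follows that $T$ is elliptic and $F$ is proportional to a fibre. The divisor $D_{(2,1,22)}$ differs from its image under $\iota$, because $\Gamma_{44}$ preserves the two families of isotropic planes modulo 11, while $\iota$ exchanges them. So it cuts out on $T$ a curve meeting $F$ once. Hence $F$ is a fibre and there is a section.

The divisor $D_{(3,1,15)}$ also meets $F$. It cuts out rational curves on $T$, since only the exponents with $m=1,2$ contribute on it. So the base is rational, and $\kappa(T)=1$ forces $p_g(T)\ge2$. As $H^1(K_X)=0$, we get $h^0(2K_X)\ge h^0(K_X+T)\ge4$, a contradiction. ∎

## 5. Kodaira dimension two

**Proposition 5.1.** *$\kappa(\mathcal A_t)=2$ for $t=49,55,72,90$.*

*Proof:* Take $x$ and the two lifts $F_1,F_2$ from Lemma 2.2, and put $\nu=\nu(x)$. The sublattice $U\oplus\mathbb Zx\cong U\oplus\langle2\nu\rangle$ of $L$ defines a modular curve $B$. The group $\Gamma_0(\nu)$ acts on this sublattice, and extends by the identity on its complement to a subgroup of $\Gamma_t/\pm1$. We calculate on the orbifold $X_0(\nu)$. It has $2d$ cusps and $\deg\lambda=d$, where $d=1$ for $\nu=5$ and $d=2$ for $\nu=6$.

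The stabiliser of $B$ in $\mathrm O^+(L)$ permutes the cusps transitively. Indeed, the reflection in a root of $U$ gives the Fricke involution. For $t=90$ another Atkin–Lehner involution is given by the reflection in the $(-4)$-vector $x+2f_1+4f_2$, where $f_1,f_2$ is an isotropic basis of $U$ with $(f_1,f_2)=-1$. So Lemma 2.2 applies at every cusp.

The restriction of $F_i$ to $B$ is a section of $\lambda^3$ with order at least 2 at each cusp. Since $3d<4d$, it vanishes. The determinant of the first normal derivatives of $F_1,F_2$ is then a section of $\lambda^8$, with order at least 4 at each cusp. It is nonzero by Lemma 2.2. So these $8d$ zeros are all its zeros.

Consequently $dF_1$ and $dF_2$ are independent along $B$. At each cusp, $F_1$ and $F_2$ cut out two distinct lines on the boundary plane, meeting on $B$.

Let $T$ be the surface defined by a general combination $F$ of $F_1,F_2$. It is smooth, as an orbifold, along $B$ and along the lines $V_i$ that it cuts on those planes. The residue of $F_1^2\,dZ/F$ is a 2-form that is regular on a smooth model of $T$. Near these curves its divisor is
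$$Z=2B+\sum V_i .$$
Since $F_1$ cuts out $B+2\sum V_i$ near $B$, we have $B^2=3d-4d=-d$. Hence $Z\cdot B=0$. Adjunction on $V_i$ gives $2+V_i^2=-2-V_i^2$, so $Z\cdot V_i=0$ too.

An element stabilising a point of $V_i$ fixes the cusp, permutes the vertices of the plane and preserves a general line through the cusp. So it is trivial. An element stabilising an interior point of $B$ acts on $\lambda$ by $\pm1$, because the normaliser of $\Gamma_0(\nu)$ has elliptic points of order 2 only. It therefore acts trivially on $K_T=\lambda^6$. So $T$ has at worst Du Val singularities along $Z$.

On a resolution of $T$, the pull-back of $Z$ is thus a nonzero nef part of a canonical divisor, with $Z^2=K_T\cdot Z=0$. Hence $\kappa(T)=1$, and we apply Lemma 2.1. ∎

In the last six cases we use the net of lifts of the following blocks. They span the space of Jacobi cusp forms, which has dimension 3 by [SZ], so the net is stable under $W$. The last column gives the vertices $(n,r)$ of the Newton polygon of a general member, between slopes $0$ and $\frac12$.

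| $t$ | blocks | common factor | vertices |
|---|---|---|---|
| 41 | [31,7,3], [19,19,3], [27,7,7] | [7,7,3] | (1,12), (2,18), (3,22), (6,31), (8,36) |
| 47 | [27,13,7], [21,19,7], [21,13,13] | [13,7,3] | (1,13), (2,19), (4,27), (7,36), (9,41) |
| 52 | [28,21,3], [21,19,12], [27,13,12] | [13,12,3] | (1,14), (2,20), (5,32), (7,38), (9,43) |
| 66 | [28,19,19], [52,7,7], [31,28,7] | [28,7,7] | (1,16), (3,28), (5,36), (10,51), (12,56) |
| 63 | [31,19,13], [43,13,7], [37,13,13] | [13,7,7] | (1,15), (2,22), (3,27), (5,35), (10,50), (13,57) |
| 84 | [28,28,28], [43,28,13], [49,28,7] | [28,13,7] | (1,18), (2,25), (3,31), (4,36), (7,48), (13,66), (16,73) |

Let $R$ be the fixed part of the net, $T$ a general member of its moving part, and $C=T\cap S$. Then $T$ is fibred over a line in $\mathbb P^2$. Call a divisor on $X$ *horizontal* if it dominates $\mathbb P^2$, and a curve on $T$ horizontal if it dominates this line.

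**Lemma 5.2.** *The divisor $S$, and the divisor $D_y$ in the table below, are horizontal and not in $R$.*

| $t$ | $y$ | $x$ | $\ell_1,\ \ell_2,\ \ell_3$ | form on $y^\perp$ |
|---|---|---|---|---|
| 41 | (6,1,7) | $e$ | (2,18,1), (1,12,1), (3,31,2) | (5,2,33) |
| 47 | (7,2,27) | (3,1,16) | (9,58,2), (4,27,1), (10,75,3) | (12,8,17) |
| 52 | (11,2,19) | (6,1,9) | (2,20,1), (3,35,2), (6,61,3) | (16,16,17) |
| 66 | (5,2,53) | $e$ | (10,51,1), (12,56,1), (19,100,2) | (12,12,25) |
| 63 | (11,2,23) | (5,1,13) | (2,22,1), (5,50,2), (9,95,4) | (9,0,28) |
| 84 | (5,1,17) | $e$ | (3,31,1), (4,36,1), (8,73,2) | (16,16,25) |

Here $\nu(y)=1$. The last column, for later use, gives the discriminant as a reduced binary quadratic form on $y^\perp=\{\ell:y(\ell)=0\}$.

*Proof:* We have $y(\ell_i)=1$. The coefficients of the three lifts at $\ell_1,\ell_2,\ell_3$ form, after reordering, a triangular matrix with nonzero diagonal. In particular $D_y\not\subset R$.

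The only cuspidal exponents with $x(\ell)=y(\ell)=1$ are $\ell_1$ and $\ell_2$, so the corresponding boundary curve of $D_y$ maps onto a line. The coefficient at $\ell_3$ shows that $D_y$ does not map into that line. So $D_y$ is horizontal.

The same argument applies to $S$. Its polygon has an edge of length one, exactly one end of which occurs in one of the blocks. ∎

**Lemma 5.3.** *The curve $C$ is a section of the fibration of $T$ and is disjoint from $R$. There is a smooth model $T^+$ of $T/\iota$ on which its image $C^+$ has square $2,1,1,0,2,1$ for $t=41,47,52,66,63,84$ respectively.*

*Proof:* Subtracting the polygon of the common factor gives the slopes of the ends of $C$. They are
$$0,0,0,0,\tfrac16,\tfrac14,\tfrac13,\tfrac25,\tfrac12\qquad\text{for }t=41,47,52,66,$$
$$0,0,0,0,0,\tfrac17,\tfrac15,\tfrac14,\tfrac13,\tfrac13,\tfrac37,\tfrac12\qquad\text{for }t=63,84.$$
In every case there are $3\Lambda+3$ ends, $\delta=4$, and $x(\ell)=1$ on the edge belonging to each end.

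By Lemma 4.1, the divisor of a general form in the net meets $C$ exactly once. This point moves, because $S$ is horizontal. So $C$ is a section, and it misses $R$ and all base points. In particular it misses the 2- and 3-torsion sections, where the common factor vanishes, and so lies where the compactification is smooth. Adjunction gives $K_T\cdot C=2$ and $C^2=-4$.

The involution $\iota$ preserves the fibres of $T$. Consider an end with $\gcd(b,t)=1$ and $\nu(x)=b-1$. Then $e'=bx-(b-1)e$ defines $\iota S$, and $e'(\ell)=1$ on the edge. So $C$ is joined to $\iota C$ by a chain of $b-1$ curves of square $-2$, which lie in a fibre and miss $R$. For $b=1$ the two curves simply meet.

Contract each chain to a point of type $A_{b-1}$. There $\iota$ exchanges the two branches and acts by $-1$ on a generator of $K_T$. The local group is therefore a dihedral reflection group, and the quotient is smooth. Each such end adds 1 to the square of $C^+$, starting from $-4$.

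These ends are those of slope $0$, together with $\frac14,\frac12$ for $t=41$, with $\frac12$ for $t=47,63$, and with $\frac13$ for $t=52$. Finally, resolve the singularities away from $C^+$. ∎

**Proposition 5.4.** *$\kappa(\mathcal A_t)=2$ for $t=41,47,52,63,66,84$.*

*Proof:* By Lemma 2.1 we must show that $R$ has no horizontal component. Such a component would give a horizontal curve $R^+\subset T^+$ disjoint from $C^+$.

An end of $C$ of slope $j/b$ has $(j,b,0)\in x^\perp$. So it can lie on $wD_y$ or $\iota wD_y$, for $w\in W$, only if
$$\nu(x)=1\ \text{ and }\ y^\perp\text{ has a vector of discriminant }b^2\text{ with }r\equiv\pm wb \bmod 2t. \tag{4}$$

Suppose $t\ne66$, so that $c=(C^+)^2>0$. Then the fibration of $T^+$ is a ruling. Contract the fibre components that miss $C^+$. We obtain a Hirzebruch surface on which $R^+$ misses $C^+$. It must be $\mathbb F_c$, with $R^+$ as negative section. Therefore every other horizontal curve has intersection number at least $c$ with $C^+$.

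For $t=47,52,63$, no end satisfies (4) with $w=1$. For $t=41$ only the end of slope $\frac16$ does, and there $c=2$. For $t=84$ take $w=55$. The only end with $\nu(x)=1$ has $b=5$, and the vectors of discriminant 25 in $y^\perp$ have $r=\pm5,\pm37$, whereas $5w\equiv-61$.

So in each case $D_y$, or $wD_y$ if $t=84$, gives a horizontal curve other than $R^+$ whose intersection number with $C^+$ is less than $c$. This is a contradiction.

Now let $t=66$. Let $w_2=67$ and $w_3=89$ be the elements of $W$ that are $-1$ only at 2 and only at 3. Lemma 5.3 also applies to $C_3=T\cap w_3S$. The end of $C$ of slope $\frac13$ lies on $\iota w_3S$, and no other end lies on $w_3S\cup\iota w_3S$.

So $C^+$ and $C_3^+$ are rational curves of square 0 meeting once. They define a birational morphism $T^+\to\mathbb P^1\times\mathbb P^1$, which takes the fibres to a pencil of curves of bidegree $(1,1)$. Hence at most two horizontal curves miss $C^+\cup C_3^+$. The curve $R^+$ would be one of them, so it suffices to find two others.

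The first comes from $w_2D_y$. Among the ends with $\nu(x)=1$, only $b=5$ has $b^2$ represented on $y^\perp$. It is represented with $r=\pm5,\pm49$, whereas $5w_2\equiv\pm61$ and $5w_2w_3\equiv\pm17$. So (4) fails for both $C$ and $C_3$.

The second comes from the Humbert surface $\mathcal H$ of discriminant 33, which is irreducible and $W$-invariant. Since 33 is not a square, $\mathcal H$ misses the open part of $S$. Near the cusp, its branches are given by setting a monomial equal to a constant. The exponent $\ell$ of that monomial has $m>0$ and $r\equiv33\bmod 66$. The identity
$$4tbm\,x(\ell)=(br-2tjm)^2+4t\nu(x)m^2-33b^2$$
shows that $x(\ell)\ge0$ at every end of $C$. So $\mathcal H$ misses $C$, and likewise $C_3$.

Equality holds for $x=(4,1,17)$ and $\ell=(4,33,1)$. So $\mathcal H$ meets $D_x$ in a curve on which a general form of the net does not vanish identically. Thus $\mathcal H\not\subset R$.

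This curve maps onto the line spanned by the coefficient functionals $c(3,28)$ and $c(5,36)$. Applying $w_3$ gives the line spanned by $c(1,16)$ and $c(5,36)$. These three functionals are independent on our three blocks. So the image of $\mathcal H$ contains two different lines, and $\mathcal H$ is horizontal. ∎

Theorem A follows from Propositions 3.1, 3.3, 3.4, 4.2, 4.3, 5.1 and 5.4.
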